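\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar{\partial}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Failure of $C^{2,\alpha}$ regularity for the special Lagrangian equation with bounded Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a solution of the special Lagrangian equation on $\R^{5}$ which is homogeneous of degree two and is not a quadratic polynomial. The graph of its gradient is a non-flat special Lagrangian cone. Hence $C^{1,1}$ solutions need not be $C^{2}$, and Lipschitz special Lagrangian graphs need not be smooth. We also obtain such solutions in every higher dimension, for an interval of phases. As an application, we show that a bound on the Hessian does not imply $C^{2}$ regularity for the deformed Hermitian-Yang-Mills equation. The dimension five and the size of the singular set are both optimal for the special Lagrangian equation.
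\end{abstract}

\section{Introduction}
For many fully nonlinear elliptic equations in geometry, a solution with bounded second derivatives is automatically of class $C^{2,\alpha}$. This goes back to Evans \cite{Ev} and Krylov \cite{Kr}. Tosatti-Wang-Weinkove-Yang \cite{TWWY} proved the corresponding estimate for a large family of equations in complex and almost complex geometry, and Chu \cite{Ch} obtained it with the optimal H\"{o}lder exponent. All of these results use the concavity of the operator.

In this paper, we study the basic geometric equation for which concavity is not available. It is the special Lagrangian equation
\begin{equation}\label{SL}
\sum_{j=1}^{n}\arctan\lambda_{j}(D^{2}u)=\Theta,
\end{equation}
where $\lambda_{j}(D^{2}u)$ are the eigenvalues of the Hessian and the phase $\Theta$ is a constant. By Harvey-Lawson \cite{HL}, it says that the graph $\{x+iDu(x)\}\subset\C^{n}$ is special Lagrangian, and such a graph is volume minimizing. If $D^{2}u$ is bounded, then (\ref{SL}) is uniformly elliptic and the graph is Lipschitz. The question is whether $u$ must then be smooth. By the monotonicity formula and Allard's theorem, this amounts to asking whether every $C^{1,1}$ solution which is homogeneous of degree two is a quadratic polynomial. Let us review what is known.

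When $|\Theta|\geq(n-2)\frac{\pi}{2}$, Yuan \cite{Y3} observed that the level set of the operator is convex, so the Evans-Krylov theory applies. In this range Wang-Yuan \cite{WY2} also proved interior Hessian estimates. For arbitrary phase, homogeneous solutions are quadratic under convexity assumptions or restrictions on the eigenvalues, see Jost-Xin \cite{JX}, Yuan \cite{Y2}, Tsui-Wang \cite{TW}, Warren-Yuan \cite{WaY} and Mooney-Shankar \cite{MSh}.

In low dimensions no restriction is needed. For $n=3$, minimal graphical cones are flat by Barbosa \cite{Ba} and Fischer-Colbrie \cite{FC}, and Yuan \cite{Y1} proved the $C^{2,\alpha}$ estimate in terms of the $C^{1,1}$ norm. For $n=4$, Nadirashvili-Vl\u{a}du\c{t} \cite{NV3} proved that a homogeneous solution of degree two which is real analytic away from the origin is quadratic. By Federer's dimension reduction, it follows that $C^{1,1}$ solutions of (\ref{SL}) are real analytic when $n\leq4$, and that their singular set has Hausdorff dimension at most $n-5$ in general.

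When $|\Theta|<(n-2)\frac{\pi}{2}$, singular solutions with \emph{unbounded} Hessian are known. Nadirashvili-Vl\u{a}du\c{t} \cite{NV2} and Wang-Yuan \cite{WY1} constructed $C^{1,\alpha}$ examples, and Mooney-Savin \cite{MS} constructed Lipschitz examples which are not $C^{1}$ (see also Fan-Li-Wang \cite{FLW}). In the $C^{1,\alpha}$ examples the Lagrangian submanifold is smooth, and only its projection to $\R^{n}$ is singular.

Singular solutions with \emph{bounded} Hessian are known for other uniformly elliptic equations, by Nadirashvili-Vl\u{a}du\c{t} \cite{NV1} in dimension twelve, by Nadirashvili-Tkachev-Vl\u{a}du\c{t} \cite{NTV} in dimension five, and by the recent preprint \cite{Four} in dimension four. There one chooses the function first and then builds an operator to fit it. Lawson-Osserman \cite{LO} found Lipschitz minimal graphs which are singular cones, but they are not Lagrangian. For (\ref{SL}) itself, to the best of our knowledge, the question has remained open in every dimension $n\geq5$.

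We answer it in the negative. Let $V\cong\R^{5}$ be the space of traceless real symmetric $3\times3$ matrices, with the Euclidean norm $|X|^{2}=\tr X^{2}$. For $X\neq0$ we write
\begin{equation*}
\rho(X)=3\sqrt{6}\,\frac{\det X}{|X|^{3}}\in[-1,1].
\end{equation*}

\begin{theorem}\label{Main Theorem}
There is an odd real analytic function $g\not\equiv0$ on $[-1,1]$ such that
\begin{equation}\label{ansatz}
u(X)=|X|^{2}g(\rho(X)),\qquad u(0)=0,
\end{equation}
satisfies
\begin{equation*}
\sum_{j=1}^{5}\arctan\lambda_{j}(D^{2}u)=0\quad\text{in }\R^{5}\setminus\{0\}.
\end{equation*}
The function $u$ has bounded Hessian and is a viscosity solution in all of $\R^{5}$. It is real analytic away from the origin and is not twice differentiable at the origin.
\end{theorem}

Thus the graph of $Du$ is a non-flat special Lagrangian cone in $\C^{5}$ which is also an entire Lipschitz graph. By the results recalled above, no such cone exists in a lower dimension. Our next result shows that the bound $n-5$ for the singular set is attained as well.

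\begin{theorem}\label{General Theorem}
There is $\varepsilon_{0}>0$ with the following property. For every $n\geq5$ and every $\Theta$ with
\begin{equation*}
|\Theta|<(n-5)\frac{\pi}{2}+\varepsilon_{0},
\end{equation*}
equation (\ref{SL}) has a viscosity solution in $\R^{n}$ which is homogeneous of degree two and has bounded Hessian. It is real analytic outside $\{0\}\times\R^{n-5}$ and is not twice differentiable at any point of this subspace.
\end{theorem}

The space $V$ and the cubic $\det X$ come from \cite{NTV}, whose example corresponds to a linear function $g$. The reduction to an ordinary differential equation by symmetry, followed by a shooting argument, is in the tradition of Hsiang-Lawson \cite{HsL} and Hsiang \cite{Hs}. The main difficulty here is that the cone has to remain a graph. We overcome it with two estimates. Lemma \ref{continuation lemma} shows that the tangent planes cannot become vertical in the relevant interval. Lemma \ref{large lemma} shows that the sign change needed for the shooting occurs before the initial tangent plane becomes vertical. No numerical computation is used.

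We do not treat the subcritical phases outside the range of Theorem \ref{General Theorem}. We also do not decide whether there is a \emph{smooth} entire solution with bounded Hessian which is not quadratic.

In Section 2 we prove Theorem \ref{Main Theorem}. In Section 3 we pass to other phases and dimensions and prove Theorem \ref{General Theorem}. Section 4 contains an application to the deformed Hermitian-Yang-Mills equation on compact manifolds. Two elementary lemmas needed in Section 2 are proved in Section 5.

\section{The proof of Theorem \ref{Main Theorem}}
We first reduce Theorem \ref{Main Theorem} to a boundary value problem for an ordinary differential equation. Every $X\in V$ is conjugate under $SO(3)$ to
\begin{equation*}
X(r,\theta)=r\sqrt{\tfrac{2}{3}}\,\diag\left(\cos\theta,\ \cos(\theta+\tfrac{2\pi}{3}),\ \cos(\theta-\tfrac{2\pi}{3})\right)
\end{equation*}
for some $r\geq0$ and $\theta\in[0,\frac{\pi}{3}]$. Here $(r,\theta)$ are polar coordinates on the plane of diagonal matrices in $V$, and $\rho(X(r,\theta))=\cos3\theta$. For a function $u$ of the form (\ref{ansatz}), we write
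\begin{equation*}
f(\theta)=g(\cos3\theta),\qquad v=2f,\qquad q=-f'.
\end{equation*}
For $0<\theta<\frac{\pi}{3}$ we shall use the notation
\begin{equation*}
c=\cot3\theta,\qquad t_{j}=\cot\left(\theta+\frac{j\pi}{3}\right),\qquad \mu_{j}=v-qt_{j}\quad(j=0,1,2),\qquad A=1+iv.
\end{equation*}
The numbers $t_{j}$ are the roots of $t^{3}-3ct^{2}-3t+c=0$. Therefore
\begin{equation}\label{Pi}
\Pi:=\prod_{j=0}^{2}(1+i\mu_{j})=A(A^{2}+3q^{2})-icq(3A^{2}+q^{2}).
\end{equation}
We define
\begin{equation*}
\cM=\re(A\Pi),\qquad \cN=\im\left((A^{2}+q^{2})\Pi\right).
\end{equation*}

\begin{lemma}\label{reduction lemma}
Let $u$ be given by (\ref{ansatz}) with $g\in C^{2}([-1,1])$. At the point $X(r,\theta)$, where $r>0$ and $0<\theta<\frac{\pi}{3}$, we have
\begin{equation*}
\im\det(I+iD^{2}u)=\cN-\cM q'.
\end{equation*}
\end{lemma}

\begin{proof}
Since $u$ is invariant under conjugation, $Du(RXR^{T})=R\,Du(X)R^{T}$ for all $R\in SO(3)$. Taking $R$ diagonal, we see that $Du$ maps diagonal matrices to diagonal matrices. On this plane $u=r^{2}f(\theta)$, so
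\begin{equation*}
Du=vX-q\,\partial_{\theta}X.
\end{equation*}
The Hessian preserves the plane, and in the polar frame it acts there by the matrix
\begin{equation*}
\begin{pmatrix} v & -q\\ -q & v-q'\end{pmatrix}.
\end{equation*}
Differentiating in $R$ gives $D^{2}u(X)[B,X]=[B,Du(X)]$ for antisymmetric $B$. Hence each of the three off-diagonal directions is an eigenvector. The eigenvalue is a difference of two diagonal entries of $Du$ divided by the corresponding difference for $X$. The differences of the entries of $X$ are $\pm\sqrt{2}\,r\sin(\theta+\frac{j\pi}{3})$, so these eigenvalues are $\mu_{0},\mu_{1},\mu_{2}$. We conclude that
\begin{equation*}
\det(I+iD^{2}u)=(A^{2}+q^{2}-iq'A)\,\Pi,
\end{equation*}
and the lemma follows.
\end{proof}

We need two expressions for $\cM$ and $\cN$. The first is polynomial. Writing $p=v^{2}$ and $y=q^{2}$, we obtain from (\ref{Pi}) that
\begin{equation}\label{polynomial form}
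\cM=m_{0}+cqv\,m_{1},\qquad \cN=v\,n_{0}-cq\,n_{1},
\end{equation}
where
\begin{equation}\label{mn}
\begin{aligned}
m_{0}&=1-6p+p^{2}+3y(1-p), & m_{1}&=9-3p+y,\\
n_{0}&=5-10p+p^{2}+4y(3-p)+3y^{2},\qquad & n_{1}&=3(1-6p+p^{2})+4y(1-p)+y^{2}.
\end{aligned}
\end{equation}
The second uses the angle
\begin{equation*}
\Psi(\theta,v,q)=\arctan v+\sum_{j=0}^{2}\arctan\mu_{j},
\end{equation*}
which is an argument of $A\Pi$. On the open set
\begin{equation*}
\cO=\left\{(\theta,v,q)\ \Big|\ 0<\theta<\frac{\pi}{3},\ |\Psi(\theta,v,q)|<\frac{\pi}{2}\right\}
\end{equation*}
we have $\cM=|A\Pi|\cos\Psi>0$. Since $(A^{2}+q^{2})\Pi=(A+q^{2}\bar{A}/|A|^{2})A\Pi$, the equations $v'=-2q$ and $\cM q'=\cN$ take the form
\begin{equation}\label{ODE}
v'=-2q,\qquad q'=\frac{\cN}{\cM}=v+\tan\Psi+\frac{q^{2}}{1+v^{2}}(\tan\Psi-v).
\end{equation}
This is a real analytic system on $\cO$. By a solution of (\ref{ODE}) we always mean one whose graph lies in $\cO$.

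The point $\theta=0$ is singular for (\ref{ODE}). By Lemma \ref{local lemma}, for each $a\in[0,\sqrt{3})$ there is a solution $(v_{a},q_{a})$ near $\theta=0$ such that $v_{a}$ is an even real analytic function and
\begin{equation}\label{initial data}
v_{a}(0)=a,\qquad q_{a}(0)=0,\qquad q_{a}'(0)=k(a):=a+\tan\left(\frac{3}{2}\arctan a\right).
\end{equation}
It depends analytically on $a$, and it vanishes identically for $a=0$. We extend it to its maximal interval of existence. Note that $k(a)\rightarrow\infty$ as $a\rightarrow\sqrt{3}$.

Theorem \ref{Main Theorem} will be deduced from the following ODE theorem.

\begin{theorem}\label{ODE Theorem}
There is $a\in(0,\sqrt{3})$ such that $(v_{a},q_{a})$ is defined on $[0,\frac{\pi}{6}]$ and $v_{a}(\frac{\pi}{6})=0$.
\end{theorem}

The proof rests on the next four lemmas. We drop the subscript $a$ when no confusion can arise.

\begin{lemma}\label{monotonicity lemma}
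If $0<\theta\leq\frac{\pi}{6}$, $v\geq0$ and $q\geq0$, then
\begin{equation*}
\frac{\partial\Psi}{\partial q}\leq-\frac{12vq}{|\Pi|^{2}}.
\end{equation*}
\end{lemma}

\begin{proof}
We have $|\Pi|^{2}\partial_{q}\Psi=\im(\bar{\Pi}\,\partial_{q}\Pi)$, where
\begin{equation*}
\bar{\Pi}=\bar{A}(\bar{A}^{2}+3y)+icq(3\bar{A}^{2}+y),\qquad \partial_{q}\Pi=6qA-3ic(A^{2}+y).
\end{equation*}
Multiplying out, we get
\begin{equation*}
\begin{split}
|\Pi|^{2}\partial_{q}\Psi&=-12vq(1+p)-3c\left((1+p)^{2}+4y+3y^{2}\right)+6cy\left(3(1+p)+y\right)-12c^{2}vqy\\
&=-3c(1+p-y)^{2}-12vq\left(1+v^{2}-cqv+c^{2}q^{2}\right).
\end{split}
\end{equation*}
Since $c\geq0$ and $v^{2}-cqv+c^{2}q^{2}\geq0$, the lemma follows.
\end{proof}

\begin{lemma}\label{continuation lemma}
For every $a\in(0,\sqrt{3})$ there is $T=T(a)\in(0,\frac{\pi}{6}]$ such that the solution is defined on a neighborhood of $[0,T]$, the functions $v$ and $q$ are positive on $(0,T)$, and one of the following holds:
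\begin{enumerate}
\item[(i)] $T<\frac{\pi}{6}$, $v(T)=0$ and $v'(T)<0$;
\item[(ii)] $T=\frac{\pi}{6}$ and $v(T)>0$;
\item[(iii)] $T=\frac{\pi}{6}$ and $v(T)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the supremum of those $\tau\leq\frac{\pi}{6}$ for which the solution exists and $v>0$ on $(0,\tau)$. By (\ref{initial data}), $q>0$ for small $\theta>0$. At a first zero of $q$ in $(0,T)$ we would have $\Psi=4\arctan v\in(0,\frac{\pi}{2})$, and then (\ref{ODE}) would give $q'>0$, which is impossible. Thus
\begin{equation*}
q>0\quad\text{and}\quad 0<v<a<\sqrt{3}\quad\text{on }(0,T).
\end{equation*}
Fix $\theta_{0}\in(0,T)$. We claim that on $[\theta_{0},T)$ the solution stays in a compact subset of $\cO$. Below, $C$ denotes positive constants which may depend on $\theta_{0}$ and $a$. In particular $|t_{j}|\leq C$.

We first bound $\Psi$ from above. Since $t_{j}'=-(1+t_{j}^{2})$, we have $\mu_{j}'=q(t_{j}^{2}-1)-q't_{j}$. Using $1+v^{2}\leq4$, we obtain along the solution
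\begin{equation*}
\Psi'=q'\partial_{q}\Psi-\frac{2q}{1+v^{2}}+\sum_{j=0}^{2}\frac{q(t_{j}^{2}-1)}{1+\mu_{j}^{2}}\leq q'\partial_{q}\Psi-\frac{q}{2}+\sum_{j=0}^{2}\frac{qt_{j}^{2}}{1+\mu_{j}^{2}}.
\end{equation*}
By the Cauchy-Schwarz inequality, $q^{2}t_{j}^{2}=(v-\mu_{j})^{2}\leq4(1+\mu_{j}^{2})$. Hence
\begin{equation}\label{Psi derivative}
\Psi'\leq q'\partial_{q}\Psi-\frac{q}{2}+\min\left(\frac{12}{q},\,Cq\right).
\end{equation}
Consider a point where $\Psi\geq\frac{\pi}{3}$. There $\tan\Psi>v$, so (\ref{ODE}) gives $q'\geq\tan\Psi>0$. If $q\geq5$, then (\ref{Psi derivative}) and Lemma \ref{monotonicity lemma} show that $\Psi'<0$. If $q\leq5$, then $|\Pi|\leq C$. Moreover, Lemma \ref{monotonicity lemma} implies
\begin{equation*}
4\arctan v=\Psi(\theta,v,0)\geq\Psi(\theta,v,q)\geq\frac{\pi}{3},
\end{equation*}
so $v\geq\tan\frac{\pi}{12}$. In this case (\ref{Psi derivative}) and Lemma \ref{monotonicity lemma} give
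\begin{equation*}
\Psi'\leq q\left(C-C^{-1}\tan\Psi\right).
\end{equation*}
Therefore there is $\Psi_{0}<\frac{\pi}{2}$ such that $\Psi'<0$ whenever $\Psi\geq\Psi_{0}$. It follows that $\tan\Psi\leq C$ on $[\theta_{0},T)$.

Next we bound $q$. By (\ref{ODE}),
\begin{equation*}
\left(\log(1+v^{2}+q^{2})\right)'=\frac{2q(\tan\Psi-v)}{1+v^{2}}\leq-Cv'.
\end{equation*}
Since $0<v<\sqrt{3}$, integration gives $q\leq C$.

Finally we bound $\Psi$ from below. For $0<\theta\leq\frac{\pi}{6}$ we have $t_{1}\leq\frac{1}{\sqrt{3}}\leq-t_{2}$, so $\mu_{1}+\mu_{2}\geq0$. Hence
\begin{equation*}
\Psi\geq\arctan\mu_{0}\geq-\arctan C.
\end{equation*}

This proves the claim, and so the solution extends beyond $T$. By the definition of $T$, either $T=\frac{\pi}{6}$ or $v(T)=0$. If $v(T)=0$, then $q(T)>0$, because otherwise the solution would vanish identically by uniqueness.
\end{proof}

\begin{lemma}\label{small lemma}
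If $a>0$ is sufficiently small, then case (ii) of Lemma \ref{continuation lemma} occurs.
\end{lemma}

\begin{proof}
The zero solution is defined on $[0,\frac{\pi}{3})$. By analytic dependence on $a$, for small $a$ the solution is defined on $[0,\frac{\pi}{6}]$, and $v_{a}=aw+O(a^{2})$ uniformly on this interval. The function $w$ is smooth, with $w(0)=1$. By (\ref{polynomial form}) and (\ref{mn}), the linearization of the second equation in (\ref{ODE}) is $q'=5v-3cq$. Thus
\begin{equation*}
w''+3\cot3\theta\,w'+10w=0.
\end{equation*}
It suffices to show that $w>0$ on $[0,\frac{\pi}{6}]$. The function $h=\cos3\theta$ satisfies the same equation with $10$ replaced by $18$, so
\begin{equation*}
\left(\sin3\theta\,(w'h-wh')\right)'=8\sin3\theta\,wh.
\end{equation*}
If $w$ had a first zero $\theta_{1}\leq\frac{\pi}{6}$, integration over $[0,\theta_{1}]$ would give $w'(\theta_{1})h(\theta_{1})>0$. But $w'(\theta_{1})\leq0\leq h(\theta_{1})$, a contradiction.
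\end{proof}

\begin{lemma}\label{large lemma}
If $a<\sqrt{3}$ is sufficiently close to $\sqrt{3}$, then case (ii) of Lemma \ref{continuation lemma} does not occur.
\end{lemma}

\begin{proof}
Suppose that it occurs, so that $0<v<a$ on $(0,\frac{\pi}{6}]$. On this interval we define
\begin{equation*}
\kappa=\frac{cq}{v},\qquad \xi=\frac{v^{2}}{a^{2}},\qquad \eta=1-\xi,\qquad Z=2\kappa-3-c^{2}\eta.
\end{equation*}
By (\ref{initial data}), $q=k(a)\theta+O(\theta^{3})$ and $v=a-k(a)\theta^{2}+O(\theta^{4})$. Hence
\begin{equation*}
\lim_{\theta\rightarrow0}Z=\frac{2k(a)}{3a}-3-\frac{2k(a)}{9a}=\frac{4k(a)}{9a}-3,
\end{equation*}
which is positive when $a$ is close to $\sqrt{3}$. On the other hand, $Z(\frac{\pi}{6})=-3$. So $Z$ has a first zero $\theta_{1}\in(0,\frac{\pi}{6})$, and $Z'(\theta_{1})\leq0$.

From $c'=-3(1+c^{2})$ and $v'/v=-2\kappa/c$ we compute
\begin{equation*}
\frac{Z'}{c}=\frac{2q'}{v}+\frac{2\kappa(2\kappa-3)}{c^{2}}-6\kappa+6(1+c^{2})\eta-4\kappa\xi.
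\end{equation*}
We now work at $\theta_{1}$ and put $s=c^{2}\eta>0$. Then $2\kappa=3+s$, and the last formula becomes
\begin{equation*}
\frac{Z'}{c}=\frac{2q'}{v}+s(4\eta+\xi)-15\xi.
\end{equation*}
By (\ref{polynomial form}), $\cM=m_{0}+\kappa pm_{1}$ and $\cM q'/v=n_{0}-\kappa n_{1}$. Therefore
\begin{equation}\label{Z derivative}
\frac{2\cM Z'}{c}=4(n_{0}-\kappa n_{1})+2(m_{0}+\kappa pm_{1})\left(s(4\eta+\xi)-15\xi\right).
\end{equation}
Here
\begin{equation*}
p=a^{2}\xi\qquad\text{and}\qquad y=\frac{p\kappa^{2}}{c^{2}}=\frac{p\eta\kappa^{2}}{s}.
\end{equation*}
By Lemma \ref{polynomial lemma} with $\sigma=a^{2}$, the right hand side of (\ref{Z derivative}) is positive when $a$ is close to $\sqrt{3}$. Since $\cM>0$ and $c>0$, we get $Z'(\theta_{1})>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ODE Theorem}]
Let $\mathcal{A}$ and $\mathcal{B}$ be the sets of $a\in(0,\sqrt{3})$ for which cases (i) and (ii) of Lemma \ref{continuation lemma} occur. They are disjoint. By continuous dependence on $a$, both are open. (In case (i), $v_{a}$ takes a negative value before $\frac{\pi}{6}$, and this persists for nearby $a$.) By Lemma \ref{small lemma} and Lemma \ref{large lemma}, $\mathcal{B}$ is neither empty nor the whole interval. Hence $\mathcal{B}$ has a boundary point $a\in(0,\sqrt{3})$. It belongs to neither $\mathcal{A}$ nor $\mathcal{B}$, so case (iii) occurs for this $a$.
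\end{proof}

\begin{proof}[Proof of Theorem \ref{Main Theorem}]
Let $(v,q)$ be the solution given by Theorem \ref{ODE Theorem}. The substitution
\begin{equation*}
(\theta,v,q)\mapsto\left(\frac{\pi}{3}-\theta,\,-v,\,q\right)
\end{equation*}
changes $\mu_{j}$ into $-\mu_{2-j}$ and $\Psi$ into $-\Psi$. So it preserves $\cO$ and the system (\ref{ODE}). It fixes the point $(\frac{\pi}{6},0,q(\frac{\pi}{6}))$. By uniqueness, the solution extends to $(0,\frac{\pi}{3})$ and satisfies $v(\frac{\pi}{3}-\theta)=-v(\theta)$.

Define $g$ on $[-1,1]$ by $g(\cos3\theta)=\frac{1}{2}v(\theta)$. Then $g$ is odd, $g(1)=\frac{a}{2}\neq0$, and $g$ is real analytic on $(-1,1)$. Near $\theta=0$, the function $v$ is analytic in $\theta^{2}$, and $\theta^{2}$ is analytic in $\cos3\theta$. So $g$ is real analytic at $1$, and also at $-1$ by oddness. Thus the function $u$ in (\ref{ansatz}) is odd, homogeneous of degree two and real analytic in $V\setminus\{0\}$. In particular $Du$ is Lipschitz on $V$.

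By Lemma \ref{reduction lemma}, $\im\det(I+iD^{2}u)=0$ at all matrices with distinct eigenvalues, and hence on $V\setminus\{0\}$ by continuity. The function $\sum_{j}\arctan\lambda_{j}(D^{2}u)$ is an argument of $\det(I+iD^{2}u)$, so it takes values in $\pi\mathbb{Z}$. It is continuous on the connected set $V\setminus\{0\}$, so it is constant. It is also odd, so it is zero.

If $u$ were twice differentiable at the origin, then by homogeneity it would be a quadratic form. This is impossible for a nonzero odd function.

It remains to check the equation at the origin in the viscosity sense. Suppose that a $C^{2}$ function touches $u$ from above at $0$, and let $H$ be its Hessian at $0$. By homogeneity, $\frac{1}{2}\langle HX,X\rangle\geq u(X)$ for all $X$. Since $u$ is odd, this forces $H\geq0$, and so $\sum_{j}\arctan\lambda_{j}(H)\geq0$. Touching from below is handled in the same way.
\end{proof}

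\section{More general phases and dimensions}
In this section, we prove Theorem \ref{General Theorem}. To change the phase in dimension five we rotate the cone in $\C^{5}$, as in Yuan \cite{Y2}. Let $u$ be the function in Theorem \ref{Main Theorem}, let $L$ be the Lipschitz constant of $Du$, and define $\delta_{0}\in(0,\frac{\pi}{2})$ by $L\tan\delta_{0}=\frac{1}{2}$.

\begin{lemma}\label{rotation lemma}
For $|\delta|\leq\delta_{0}$ there is a function $u_{\delta}$ on $\R^{5}$ which is homogeneous of degree two, is not a quadratic polynomial, and is a real analytic solution of (\ref{SL}) in $\R^{5}\setminus\{0\}$ with $\Theta=5\delta$.
\end{lemma}

\begin{proof}
Let $\Phi(x)=\cos\delta\,x-\sin\delta\,Du(x)$. The map $\Phi/\cos\delta$ differs from the identity by a map with Lipschitz constant at most $\frac{1}{2}$. So $\Phi$ is a bi-Lipschitz homeomorphism of $\R^{5}$. It is homogeneous of degree one, and it is a real analytic diffeomorphism away from the origin. Define $Y$ by
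\begin{equation*}
Y(\Phi(x))=\sin\delta\,x+\cos\delta\,Du(x).
\end{equation*}
Then
\begin{equation*}
DY(\Phi(x))=\left(\sin\delta\,I+\cos\delta\,D^{2}u\right)\left(\cos\delta\,I-\sin\delta\,D^{2}u\right)^{-1}.
\end{equation*}
This matrix is symmetric with eigenvalues $\tan(\delta+\arctan\lambda_{j})$, where $|\delta+\arctan\lambda_{j}|<\frac{\pi}{2}$ by the choice of $\delta_{0}$. By symmetry and Euler's identity, $Y$ is the gradient of $u_{\delta}(x)=\frac{1}{2}x\cdot Y(x)$. Hence $u_{\delta}$ solves (\ref{SL}) with $\Theta=5\delta$. The graph of $Du_{\delta}$ in $\C^{5}$ is $e^{i\delta}$ times the graph of $Du$, so it is not a linear subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{General Theorem}]
Take $\varepsilon_{0}=5\delta_{0}$. Every $\Theta$ in the given range can be written as
\begin{equation*}
\Theta=5\delta+(n-5)\arctan b
\end{equation*}
with $|\delta|\leq\delta_{0}$ and $b\in\R$. On $\R^{5}\times\R^{n-5}$, let
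\begin{equation*}
U(x',x'')=u_{\delta}(x')+\frac{b}{2}|x''|^{2}.
\end{equation*}
By Lemma \ref{rotation lemma}, $U$ has bounded Hessian and solves (\ref{SL}) where $x'\neq0$. It is real analytic there, and it is not twice differentiable where $x'=0$. A $C^{1,1}$ function which satisfies (\ref{SL}) almost everywhere is a viscosity solution, by Bony's maximum principle (see \cite{Li}). This finishes the proof.
\end{proof}

\section{An application of Theorem \ref{Main Theorem}}
Let $(M,\omega)$ be a compact K\"{a}hler manifold of complex dimension $n$ and let $\chi$ be a smooth real $(1,1)$ form. The complex counterpart of (\ref{SL}) is the deformed Hermitian-Yang-Mills equation
\begin{equation}\label{dHYM}
\sum_{j=1}^{n}\arctan\lambda_{j}(\chi+\ddbar\varphi)=\psi,
\end{equation}
where the eigenvalues are taken with respect to $\omega$. For supercritical $\psi$, Collins-Jacob-Yau \cite{CJY} proved that a bound on $\ddbar\varphi$ implies a $C^{2,\alpha}$ estimate. For general $\psi$ and bounded $\ddbar\varphi$, equation (\ref{dHYM}) satisfies all the structure conditions of \cite{TWWY,Ch} except concavity. As in those papers, we do not require $\chi$ to be closed.

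\begin{theorem}\label{dHYM Theorem}
For every $n\geq5$ there are a flat complex torus $(M,\omega)$ of dimension $n$ and a function $\varphi\in C^{1,1}(M)\setminus C^{2}(M)$ which solves (\ref{dHYM}) almost everywhere in each of the following situations:
\begin{enumerate}
\item[(a)] $\chi=0$, and $\psi$ is a suitable smooth function;
\item[(b)] $\psi=0$, and $\chi$ is a suitable smooth real $(1,1)$ form.
\end{enumerate}
In both cases $\chi$ and $\psi$ vanish near the singular set of $\varphi$, and (\ref{dHYM}) has no $C^{2}$ solution.
\end{theorem}

\begin{proof}
Let $M=\C^{n}/(4\mathbb{Z}^{n}+i\mathbb{Z}^{n})$ and $\omega=\sqrt{-1}\sum_{j}dz_{j}\wedge d\bar{z}_{j}$, and write $x'=(\re z_{1},\dots,\re z_{5})$. Choose a smooth function $\zeta$ with compact support in the unit ball of $\R^{5}$ which equals $1$ near the origin. With $u$ as in Theorem \ref{Main Theorem}, let $\varphi$ be the periodic extension of $4(\zeta u)(x')$. Then $\varphi\in C^{1,1}(M)\setminus C^{2}(M)$, and $\varphi$ is smooth outside the subtorus $S=\{x'=0\}$. Its complex Hessian is $D^{2}(\zeta u)\oplus0$.

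For (a), define $\psi$ on $M\setminus S$ by (\ref{dHYM}) with $\chi=0$. For (b), let $\chi=\tau\omega$ on $M\setminus S$, where $\tau$ is the unique real number such that
\begin{equation*}
\sum_{j=1}^{n}\arctan\left(\lambda_{j}(\ddbar\varphi)+\tau\right)=0.
\end{equation*}
The function $\psi$ is smooth on $M\setminus S$, and so is $\tau$ by the implicit function theorem. Both vanish near $S$ by Theorem \ref{Main Theorem}, so they extend smoothly to $M$.

If $\tilde{\varphi}$ were a $C^{2}$ solution, then $\varphi-\tilde{\varphi}\in W^{2,\infty}(M)$ would satisfy a linear uniformly elliptic equation with bounded measurable coefficients and no lower order terms. By the strong maximum principle \cite[Theorem 9.6]{GT} it would be constant. This contradicts $\varphi\notin C^{2}(M)$.
\end{proof}

\section{Appendix}
In this section, we prove the two lemmas which were used in Section 2. The first one is an existence statement of Briot-Bouquet type.

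\begin{lemma}\label{local lemma}
For each $a\in[0,\sqrt{3})$, the system (\ref{ODE}) has a unique germ of solution for small $\theta>0$ such that $v$ extends to an even real analytic function near $0$ and (\ref{initial data}) holds. This solution is jointly analytic in $(\theta,a)$.
\end{lemma}

\begin{proof}
Put $t=\theta^{2}$ and $q=\theta w$. Then $q^{2}=tw^{2}$ and $cq=w\sqrt{t}\cot(3\sqrt{t})$. So $\cM$ and $\cN$ are holomorphic functions of $(t,v,w)$ for small $t$. Let $R=\cN/\cM$ and $G=\frac{1}{2}(R+w)$. Since $q'=w+2t\,dw/dt$, the system (\ref{ODE}) becomes
\begin{equation}\label{regular form}
\frac{dv}{dt}=-w,\qquad \frac{d}{dt}(tw)=G(t,v,w).
\end{equation}

At $t=0$ we have $A\Pi=A^{3}(A-iw)$, and $R$ is determined by $\im\left(A^{3}(A-iw)(A-iR)\right)=0$. At the point $(t,v,w)=(0,a,k(a))$, we have $\arctan(v-w)=-\frac{3}{2}\arctan a$, and hence
\begin{equation*}
\Psi=\frac{3}{2}\arctan a\in\left[0,\frac{\pi}{2}\right).
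\end{equation*}
So $\cM>0$ and $G$ is holomorphic near this point. For real $(v,w)$ near $(a,k(a))$, the value $R=R(0,v,w)$ satisfies
\begin{equation*}
3\arctan v+\arctan(v-w)+\arctan(v-R)=0.
\end{equation*}
This gives $R=k(a)$ and $\partial_{w}R=-1$ at $(0,a,k(a))$. Thus $G=k(a)$ and $\partial_{w}G=0$ there.

Fix $a_{0}\in[0,\sqrt{3})$ and let $k_{0}=k(a_{0})$. Choose $\varepsilon>0$ such that $G$ is holomorphic with $|\partial_{w}G|\leq\frac{1}{4}$ on a neighborhood of the polydisc $|t|,|v-a_{0}|,|w-k_{0}|\leq\varepsilon$. For small $\delta>0$, consider the holomorphic functions $w(t,a)$ on the bidisc $|t|,|a-a_{0}|<\delta$ with $\sup|w-k_{0}|\leq\varepsilon$. For these, (\ref{regular form}) with $v(0)=a$ is equivalent to $w=\mathcal{T}w$, where
\begin{equation*}
(\mathcal{T}w)(t,a)=\int_{0}^{1}G\left(\lambda t,\ a-\int_{0}^{\lambda t}w(\tau,a)\,d\tau,\ w(\lambda t,a)\right)d\lambda.
\end{equation*}
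In the supremum norm, with $C$ independent of $\delta$, we have
\begin{equation*}
\|\mathcal{T}w-k_{0}\|\leq\frac{\varepsilon}{4}+C\delta,\qquad \|\mathcal{T}w-\mathcal{T}\tilde{w}\|\leq\left(\frac{1}{4}+C\delta\right)\|w-\tilde{w}\|.
\end{equation*}
For small $\delta$, the map $\mathcal{T}$ therefore has a unique fixed point, and it is real for real $(t,a)$. Its value at $t=0$ solves $w=G(0,a,w)$, so it equals $k(a)$. The same contraction for fixed $a$ gives the uniqueness of the germ. Since $\Psi\rightarrow\frac{3}{2}\arctan a$ as $\theta\rightarrow0$, the solution lies in $\cO$ for small $\theta>0$.
\end{proof}

The second lemma is the algebraic inequality behind Lemma \ref{large lemma}. The polynomials $m_{0},m_{1},n_{0},n_{1}$ are those in (\ref{mn}).

\begin{lemma}\label{polynomial lemma}
There is $\sigma_{0}\in(0,3)$ with the following property. Let $\sigma\in(\sigma_{0},3)$, let $s,\xi,\eta>0$ with $\xi+\eta=1$, and put
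\begin{equation*}
p=\sigma\xi,\qquad \kappa=\frac{3+s}{2},\qquad y=\frac{p\eta\kappa^{2}}{s}.
\end{equation*}
Then
\begin{equation*}
E:=4(n_{0}-\kappa n_{1})+2(m_{0}+\kappa pm_{1})\left(s(4\eta+\xi)-15\xi\right)>0.
\end{equation*}
\end{lemma}

\begin{proof}
By (\ref{mn}),
\begin{equation*}
\begin{split}
4(n_{0}-\kappa n_{1})&=2+68p-14p^{2}-s(6-36p+6p^{2})+y\left(24+8p-8s(1-p)\right)+(6-2s)y^{2},\\
2(m_{0}+\kappa pm_{1})&=2+15p-7p^{2}+sp(9-3p)+y(6-3p+sp).
\end{split}
\end{equation*}
Collecting powers of $y$, we write
\begin{equation*}
E=E_{0}+yE_{1}+(6-2s)y^{2}.
\end{equation*}
After inserting powers of $\xi+\eta=1$, we may regard $E_{0}$ and $E_{1}$ as homogeneous polynomials in $(\xi,\eta)$ of degrees three and two. They are quadratic in $s$, and their coefficients are polynomials in $\sigma$. The coefficients of $s^{2}$ in $E_{0}$ and $E_{1}$ are
\begin{equation*}
\sigma\xi(4\eta+\xi)\left(9\eta+(9-3\sigma)\xi\right)\qquad\text{and}\qquad\sigma\xi(4\eta+\xi).
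\end{equation*}
For $\sigma=3$, expansion gives
\begin{equation*}
\begin{split}
E_{0}&=(2+2s)\eta^{3}+(180+288s+108s^{2})\xi\eta^{2}+(-447-276s+27s^{2})\xi^{2}\eta+(320+32s)\xi^{3},\\
E_{1}&=(24+16s)\eta^{2}+(-18+2s+12s^{2})\xi\eta+(93-32s+3s^{2})\xi^{2}.
\end{split}
\end{equation*}
For $\sigma<3$ the only further monomial is $s^{2}\xi^{3}$ in $E_{0}$, and its coefficient $\sigma(9-3\sigma)$ is positive. We choose $\sigma_{0}$ so that, for $\sigma\in(\sigma_{0},3)$, each of the other coefficients differs from its displayed value by less than $\frac{1}{100}$. Then
\begin{equat\ion*}
E_{0}\geq\xi\left((175+280s+100s^{2})\eta^{2}-(450+280s)\xi\eta+(310+30s)\xi^{2}\right).
\end{equation*}
The quadratic form in parentheses is positive definite, because
\begin{equation*}
4(175+280s+100s^{2})(310+30s)-(450+280s)^{2}=14500+116200s+79200s^{2}+12000s^{3}>0.
\end{equation*}
Hence $E_{0}>0$.

Next we claim that $(2s-6)y\leq3s^{2}\xi\eta$. This is clear for $s\leq3$. For $s>3$,\begin{equation*}
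(2s-6)y=p\eta(s^{2}-9)\frac{s+3}{2s}\leq3s^{2}\xi\eta.
\end{equation*}
Since $92.99-32.01s+2.99s^{2}>7$ for all $s$, it follows that
\begin{equation*}
E_{1}+(6-2s)y\geq E_{1}-3s^{2}\xi\eta\geq23\eta^{2}-19\xi\eta+7\xi^{2}>0.
\end{equation*}
Therefore $E=E_{0}+y\left(E_{1}+(6-2s)y\right)>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} J. L. M. Barbosa, \emph{An extrinsic rigidity theorem for minimal immersions from $S^{2}$ into $S^{n}$}, J. Differential Geom. 14 (1979), 355--368.

\bibitem{Ch} J. Chu, \emph{$C^{2,\alpha}$ regularities and estimates for nonlinear elliptic and parabolic equations in geometry}, Calc. Var. Partial Differential Equations 55 (2016), Art. 8.

\bibitem{CJY} T. C. Collins, A. Jacob and S.-T. Yau, \emph{$(1,1)$ forms with specified Lagrangian phase: a priori estimates and algebraic obstructions}, Camb. J. Math. 8 (2020), 407--452.

\bibitem{Ev} L. C. Evans, \emph{Classical solutions of fully nonlinear, convex, second-order elliptic equations}, Comm. Pure Appl. Math. 35 (1982), 333--363.

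\bibitem{FLW} Z. Fan, C. Li and Z. Wang, \emph{Failure of interior H\"{o}lder and gradient estimates for the subcritical special Lagrangian equation}, arXiv:2609.01531.

\bibitem{FC} D. Fischer-Colbrie, \emph{Some rigidity theorems for minimal submanifolds of the sphere}, Acta Math. 145 (1980), 29--46.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, Berlin, 2001.

\bibitem{HL} R. Harvey and H. B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982), 47--157.

\bibitem{Hs} W.-Y. Hsiang, \emph{Minimal cones and the spherical Bernstein problem, I}, Ann. of Math. 118 (1983), 61--73.

\bibitem{HsL} W.-Y. Hsiang and H. B. Lawson, \emph{Minimal submanifolds of low cohomogeneity}, J. Differential Geom. 5 (1971), 1--38.

\bibitem{JX} J. Jost and Y. L. Xin, \emph{A Bernstein theorem for special Lagrangian graphs}, Calc. Var. Partial Differential Equations 15 (2002), 299--312.

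\bibitem{Kr} N. V. Krylov, \emph{Boundedly inhomogeneous elliptic and parabolic equations}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 487--523.

\bibitem{LO} H. B. Lawson and R. Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. 139 (1977), 1--17.

\bibitem{Li} P.-L. Lions, \emph{A remark on Bony maximum principle}, Proc. Amer. Math. Soc. 88 (1983), 503--508.

\bibitem{MS} C. Mooney and O. Savin, \emph{Non $C^{1}$ solutions to the special Lagrangian equation}, Duke Math. J. 173 (2024), 2929--2945.

\bibitem{MSh} C. Mooney and R. Shankar, \emph{Semi-convex viscosity solutions of the special Lagrangian equation}, arXiv:2510.17202.

\bibitem{NTV} N. Nadirashvili, V. Tkachev and S. Vl\u{a}du\c{t}, \emph{A non-classical solution to a Hessian equation from Cartan isoparametric cubic}, Adv. Math. 231 (2012), 1589--1597.

\bibitem{NV1} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Nonclassical solutions of fully nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007), 1283--1296.

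\bibitem{NV2} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Singular solution to special Lagrangian equations}, Ann. Inst. H. Poincar\'{e} Anal. Non Lin\'{e}aire 27 (2010), 1179--1188.

\bibitem{NV3} N. Nadirashvili and S. Vl\u{a}du\c{t}, \emph{Homogeneous solutions of fully nonlinear elliptic equations in four dimensions}, Comm. Pure Appl. Math. 66 (2013), 1653--1662.

\bibitem{Four} \emph{Singular solutions for fully nonlinear elliptic PDE: four dimensions suffice}, preprint, arXiv:2612.22467.

\bibitem{TWWY} V. Tosatti, Y. Wang, B. Weinkove and X. Yang, \emph{$C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry}, Calc. Var. Partial Differential Equations 54 (2015), 431--453.

\bibitem{TW} M.-P. Tsui and M.-T. Wang, \emph{A Bernstein type result for special Lagrangian submanifolds}, Math. Res. Lett. 9 (2002), 529--535.

\bibitem{WY1} D. Wang and Y. Yuan, \emph{Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems}, Amer. J. Math. 135 (2013), 1157--1177.

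\bibitem{WY2} D. Wang and Y. Yuan, \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions}, Amer. J. Math. 136 (2014), 481--499.

\bibitem{WaY} M. Warren and Y. Yuan, \emph{A Liouville type theorem for special Lagrangian equations with constraints}, Comm. Partial Differential Equations 33 (2008), 922--932.

\bibitem{Y1} Y. Yuan, \emph{A priori estimates for solutions of fully nonlinear special Lagrangian equations}, Ann. Inst. H. Poincar\'{e} Anal. Non Lin\'{e}aire 18 (2001), 261--270.

\bibitem{Y2} Y. Yuan, \emph{A Bernstein problem for special Lagrangian equations}, Invent. Math. 150 (2002), 117--125.

\bibitem{Y3} Y. Yuan, \emph{Global solutions to special Lagrangian equations}, Proc. Amer. Math. Soc. 134 (2006), 1355--1358.

\end{thebibliography}

\end{document}
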